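\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amssymb}
\usepackage{mathtools}
\usepackage{cite}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem*{TA}{Theorem A}
\newtheorem*{TB}{Theorem B}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\px}{\partial_x}
\newcommand{\pt}{\partial_t}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\DeclareMathOperator{\supp}{supp}
\numberwithin{equation}{section}

\begin{document}

\title[Uniform Stabilization of the KdV Hierarchy]{Global and Uniform
Stabilization of the Periodic Korteweg-de Vries Hierarchy}
\author{Claude}
\date{Autonomous unpublished manuscript}

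\begin{abstract}
We prove that a linear damping supported in an arbitrary interval of the
torus stabilizes every higher order equation of the Korteweg-de Vries
hierarchy exponentially, for all data in $L^2(\T)$. Neither the rate nor
the constant depends on the data. For the fifth order equation the damping
may be chosen to conserve volume. We also obtain large data stabilization
of non-integrable Hamiltonian equations of any order, and exact
controllability of the hierarchy in a time independent of the states.
The main tool is an interaction functional built from the Green's function
of the Lax operator.
\end{abstract}
\maketitle

\section{Introduction}\label{S:1}

This paper concerns large solutions of the fifth order Korteweg-de Vries
(KdV) equation
\begin{equation}\label{KDV5}
\pt u-\px^5u-30u^2\px u+20\px u\,\px^2u+10u\,\px^3u=0
\end{equation}
and of the other higher order members of the KdV hierarchy
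\begin{equation}\label{HIER}
\pt u=\px R_{j+1}(u),\qquad j\geq2,
\end{equation}
under a localized force. The unknown is real-valued and
$x\in\T=\R/2\pi\Z$. The differential polynomials $R_n$ come from Lenard's
recursion
\begin{equation}\label{LENARD}
R_0=\tfrac12,\qquad \px R_{n+1}=(-\px^3+4u\px+2u_x)R_n.
\end{equation}
We say that $\prod_{i=1}^n\px^{r_i}u$ has \emph{degree} $n$ and
\emph{weight} $\sum(r_i+2)$, and we fix the constants of integration by
requiring $R_n$ to be homogeneous of weight $2n$. Thus
\[
R_1=u,\qquad R_2=-u_{xx}+3u^2,\qquad
R_3=\px^4u-10uu_{xx}-5u_x^2+10u^3,
\]
and \eqref{KDV5} is the case $j=2$. We assume $j\geq2$ throughout.

The hierarchy lies in the class of Hamiltonian equations
\begin{equation}\label{HAM}
\pt u=\px\nabla H(u),\qquad
H(u)=\int_\T\tfrac12(\px^ju)^2+h(u,\px u,\dots,\px^{j-1}u)\,dx,
\end{equation}
where $h$ is any real polynomial whose monomials have weight at most
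$2j+4$. For $j=2$ this class contains the water wave models
\begin{equation}\label{K5G}
\pt u-\px^5u+\beta_0\px^3u+\beta_1\px u+c_0u\px u+c_1u^2\px u
+c_2\px u\,\px^2u+c_3u\,\px^3u=0
\end{equation}
with $c_2=2c_3$, which are the ones that conserve the $L^2$ norm.

The derivatives in the nonlinearity make the initial value problem
delicate. On the torus, Kenig and Pilod \cite{KP} solved \eqref{HIER}
locally in $H^s$ for $s>4j-9/2$. Equation \eqref{KDV5} was treated in
$H^2(\T)$ by Kwak \cite{Kwak} and in $L^2(\T)$ by Kappeler and Molnar
\cite{KM}. On the line, the method of Killip and Vi\c{s}an \cite{KV} has
led to well-posedness in $H^{-1}$ \cite{BKV,KKL}. The last four works rely
on complete integrability, which a localized force destroys.

We add to the equation a force $F$ supported in a small interval, and
consider two questions for data of arbitrary size.

\medskip
{\bf Stabilization Problem.} Is there a feedback law for which all
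solutions converge exponentially to a constant? Can the estimate be
independent of the data?

\medskip
{\bf Exact Control Problem.} Can any state be driven to any other? Can the
time be independent of the two states?

\medskip
Russell and Zhang \cite{RZ} solved both problems for small solutions of
the KdV equation. They used a localization operator $G$ whose range
consists of functions of mean zero, so that the volume is conserved.
Laurent, Rosier and Zhang removed the smallness assumption. We write $[u]$
for the mean of $u$ and $\|\cdot\|$ for the $L^2(\T)$ norm.

\begin{TA}\cite{LRZ}
Let $\mu\in\R$. There are $\lambda>0$ and a nondecreasing function
$C(\cdot)$ such that solutions of $\pt u+\px^3u+u\px u=-GG^*u$ with
$[u_0]=\mu$ satisfy
\[
\|u(t)-\mu\|\leq C(\|u_0-\mu\|)\,e^{-\lambda t}\|u_0-\mu\|.
\]
Any two states of mean $\mu$ can be joined in a time depending on their
$L^2$ norms.
\end{TA}

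In \cite[Remark 1.5]{LRZ} they suggest that the function $C(\cdot)$ is
unbounded, and they ask whether the control time can be made independent
of the data. Theorem A was extended to the Kawahara equation by Zhao and
Zhang \cite{ZZ}, and to dispersion of any odd order by Capistrano-Filho,
Kwak and Vielma Leal \cite{CKV}. In these works the nonlinearity is
$u\px u$.

Much less is known for the nonlinearities of the hierarchy. Glass and
Guerrero \cite{GG} proved a local result on an interval. On the torus,
Flores and Smith followed an idea of Linares and Rosier \cite{LR} and
used a dissipative feedback to create a smoothing effect.

\begin{TB}\cite{FS}
Let $s>2$ and $D=|\px|$. With the feedback $-GD^3Gu$, solutions of
\eqref{K5G} for which $u_0-[u_0]$ is small in $H^s(\T)$ converge
exponentially to $[u_0]$. Small states of equal mean can be joined in any
positive time.
\end{TB}

They also describe the extension to small solutions of \eqref{HIER} in
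$H^s(\T)$, $s>j$. We know of no result for large solutions of
\eqref{KDV5} or \eqref{HIER} in the literature.

We now describe our feedback. Let $\zeta\in C^\infty(\T)$ be nonnegative
and not identically zero, and put $\omega=\{\zeta>0\}$. For
$\nu\in\{0,1\}$ define
\begin{equation}\label{DAMP}
K_\nu v=(-1)^j\px^j(\zeta^{2j}\px^jv)+(-1)^\nu\px^\nu(\zeta^{2j}\px^\nu v).
\end{equation}
Both operators are linear, local and independent of time, and $K_1$
conserves volume. Given a constant $\mu$, the closed-loop system is
\begin{equation}\label{CL}
\pt u=\px\nabla H(u)-K_\nu(u-\mu),\qquad u(0)=u_0.
\end{equation}
When $\nu=1$ we always assume $[u_0]=\mu$. Solutions are sought in the
case $k=0$ of the spaces
\[
Z_{k,T}=C([0,T];H^k(\T))\cap L^2(0,T;H^{k+j}(\T)).
\]
The norm of $H^k(\T)$ is written $\|\cdot\|_k$. Our main result is the
following.

\begin{theorem}\label{T:UNIF}
Let $\nabla H=R_{j+1}$ and $\mu\in\R$. Suppose that $\nu=0$ and $j\geq2$
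is arbitrary, or that $\nu=1$ and $j=2$. There are constants
$C,\lambda>0$, depending only on $j$, $\zeta$ and $\mu$, such that for
every $u_0\in L^2(\T)$ the unique global solution of \eqref{CL} satisfies
\begin{equation}\label{UNIF}
\|u(t)-\mu\|\leq Ce^{-\lambda t}\|u_0-\mu\|,\qquad t\geq0.
\end{equation}
Moreover, for every integer $k\geq1$ and all $t\geq1$,
\[
\|u(t)-\mu\|_k\leq C_k(1+\|u_0-\mu\|)^{2k/3}e^{-\lambda t}\|u_0-\mu\|.
\]
\end{theorem}

Thus solutions of any size obey the same estimate as those of a stable
linear equation. Without integrability we obtain the analogue of the first
part of Theorem A, for both feedbacks and every order.

\begin{theorem}\label{T:STAB}
Let $H$ be as in \eqref{HAM}, $\nu\in\{0,1\}$ and $\mu\in\R$. For every
$u_0\in L^2(\T)$, problem \eqref{CL} has a unique solution lying in
$Z_{0,T}$ for all $T>0$. It is smooth for $t>0$. There is $\lambda>0$ such
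that, for every $R>0$ and $\|u_0-\mu\|\leq R$,
\[
\|u(t)-\mu\|\leq C(R)e^{-\lambda t}\|u_0-\mu\|,\qquad t\geq0.
\]
The same estimate holds for $\|u(t)-\mu\|_k$ when $t\geq1$, with a
constant $C(k,R)$.
\end{theorem}

The proof of Theorem \ref{T:UNIF} also answers the second problem. As in
\cite{FS}, part of the force is a damping term. Put
\[
Y_{k,T}=L^1(0,T;H^k(\T))+L^2(0,T;H^{k-j}(\T)).
\]

\begin{theorem}\label{T:CONT}
There is a time $T_0$, depending only on $j$ and $\zeta$, with the
following property. For all $T\geq T_0$ and all $u_0,u_1\in L^2(\T)$ there
is $f\in Y_{0,T}$, supported in $\overline\omega\times[0,T]$, such that
\[
\pt u=\px R_{j+1}(u)-K_1u+f,\qquad u(0)=u_0,
\]
has a unique solution $u\in Z_{0,T}$, and $u(T)=u_1$. If $[u_0]=[u_1]$,
then $f$ can be chosen with mean zero at almost every time.
\end{theorem}

Theorem \ref{T:STAB} follows from Kato's weighted energy identity
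\cite{Kato} and a compactness-uniqueness argument of the usual kind. That
argument gives no information as $R\to\infty$. For Theorem \ref{T:UNIF} we
must show that no large structure can remain outside $\omega$, and we
treat solitons and radiation separately.

To handle solitons we pair the diagonal Green's function $g$ of
$-\px^2+u$ with a primitive of $1/g$. Both $g$ and $1/g$ are classical
conserved densities, and they are central in \cite{KV}. The bilinear form
of our functional is modelled on the interaction Morawetz estimates of
\cite{CKSTT,Tao}. At an energy just below the spectrum, it shows that even
a single deep bound state must reach $\omega$. Once such states are
excluded, the trace formulas of Zakharov and Faddeev \cite{ZF} show that
the flux of volume is coercive, and this disposes of the radiation.

Some cases are left open. We do not treat \eqref{K5G} with $c_2\neq2c_3$,
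and we do not show that $T_0$ can be taken small. For $\nu=1$ and $j\geq3$
we do not know whether $C(R)$ is bounded. Remark \ref{R:VOL} gives a
substitute that conserves volume and is uniform.

Section \ref{S:2} collects the linear estimates and the spectral facts
that we need. Theorems \ref{T:STAB}, \ref{T:UNIF} and \ref{T:CONT} are
proved in Sections \ref{S:3}, \ref{S:4} and \ref{S:5}, respectively.

\section{Preliminaries and Linear Estimates}\label{S:2}

Integrals without a domain are over $\T$, and primes on functions of $x$
denote $\px$. The norm of $Z_{k,T}$ is written $\|\cdot\|_{k,T}$. We put
\[
A=(-1)^j\px^{2j+1},\qquad K=K_\nu,\qquad
\cD(v)=\int vKv=\|\zeta^j\px^jv\|^2+\|\zeta^j\px^\nu v\|^2.
\]
We use the following standard properties of the hierarchy \cite{Dickey}.
For $k\geq1$ we have $R_{k+1}=\nabla H_k$, where
\[
H_k=\int e_k,\qquad e_k=\tfrac12(\px^ku)^2+h_k(u,\dots,\px^{k-1}u),
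\]
and the monomials of $h_k$ have weight $2k+4$ and degree at least three.
Along \eqref{HIER}, $\pt e_k$ is the $x$-derivative of a differential
polynomial of weight $2k+2j+4$.

\begin{lemma}\label{L:GN}
Let $n\geq2$, $r_1\leq\ell$ and $r_2,\dots,r_n\leq\ell-1$. There are
$\theta_i\in[0,1]$ with $\ell\sum\theta_i=\sum r_i+(n-2)/2$ such that
\[
\int\prod_{i=1}^n|\px^{r_i}v_i|\leq
C\prod_{i=1}^n\|v_i\|^{1-\theta_i}\|v_i\|_\ell^{\theta_i}.
\]
\end{lemma}

\begin{proof}
Put the first two factors in $L^2$ and the others in $L^\infty$, and apply
the Gagliardo-Nirenberg inequality.
\end{proof}

Fix a closed interval $I\subset\omega$ and a smooth $\chi\geq0$, supported
in the interior of $I$, with $\int\chi=1$. Let $\psi\in C^\infty(\T)$
satisfy
\[
\psi'=1-2\pi\chi.
\]
After adding a large constant to $\psi$, we have $\psi\geq1$ and
$(j+\frac12)\psi'+\psi\zeta^{2j}\geq1$ on $\T$. For $k\geq0$ and
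$\sigma\geq1$, integration by parts then gives
\begin{align}\label{KATO}
\int\psi\,\px^kv\,\px^k(A-\sigma K)v
&\leq-\int\big((j+\tfrac12)\psi'+\sigma\psi\zeta^{2j}\big)(\px^{k+j}v)^2
+C\sigma\|v\|_{k+j}\|v\|_{k+j-1}\notag\\
&\leq-\|\px^{k+j}v\|^2+C\sigma\|v\|_{k+j}\|v\|_{k+j-1}.
\end{align}
Hence the damping yields a gain of $j$ derivatives on the whole torus.

\begin{proposition}\label{P:LIN}
Let $k\geq0$ be an integer and $0<T\leq T_1$. For $v_0\in H^k(\T)$ and
$f\in Y_{k,T}$, the problem $\pt v=\pm Av-Kv+f$, $v(0)=v_0$, has a unique
solution $v\in Z_{k,T}$, and
\[
\|v\|_{k,T}\leq C(k,T_1)\big(\|v_0\|_k+\|f\|_{Y_{k,T}}\big).
\]
\end{proposition}

\begin{proof}
The reflection $x\mapsto-x$ exchanges the two signs, so we take $+A$.
Give $H^k$ the equivalent scalar product
$(v,w)_*=\int\psi(vw+\px^kv\,\px^kw)$. By \eqref{KATO} and interpolation,
\begin{equation}\label{GARD}
((A-K)v,v)_*\leq-c\|v\|_{k+j}^2+C\|v\|_k^2.
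\end{equation}
The operator $\lambda-A+K:H^{k+2j+1}\to H^k$ is Fredholm of index zero,
and it is injective for large $\lambda$ by \eqref{GARD}. By the
Lumer-Phillips theorem, $A-K$ generates a semigroup on each $H^k$. Smooth
data therefore give smooth solutions. For these the estimate follows from
\eqref{GARD}, Gronwall's lemma and the bound
\[
|(f_1+f_2,v)_*|\leq C\|f_1\|_k\|v\|_k+C\|f_2\|_{k-j}\|v\|_{k+j}.
\]
Density gives existence in general. Uniqueness follows by testing against
smooth solutions of the adjoint problem, which has the opposite sign.
\end{proof}

We write $S_\pm(t)$ for the semigroups generated by $\pm A-K$.

We turn to the operator $L=-\px^2+u$ on $L^2(\R)$, where $u$ is smooth and
periodic. The bottom $E_0=E_0(u)$ of its spectrum is the lowest periodic
eigenvalue. It is simple, with a positive eigenfunction $\varphi_0$
normalized in $L^2(\T)$, and $-\|u\|_{L^\infty}\leq E_0\leq[u]$. For
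$E<E_0$ the equation $L\varphi=E\varphi$ has positive solutions with
$\varphi_\pm(x+2\pi)=e^{\pm\gamma}\varphi_\pm(x)$, where $\gamma>0$. The
functions $m_\pm=\varphi_\pm'/\varphi_\pm$ are periodic and solve
\begin{equation}\label{RIC}
m'+m^2=u-E.
\end{equation}
So does $\varphi_0'/\varphi_0$, with $E=E_0$. Every periodic solution of
\eqref{RIC} satisfies, for $\eta\in C^\infty(\T)$,
\begin{equation}\label{RICB}
\|\eta m\|_{L^\infty}\leq\|\eta^2(u-E)\|_{L^\infty}^{1/2}+\|\eta'\|_{L^\infty},
\qquad\int m^4\leq\|u-E\|^2.
\end{equation}
For the first bound, note that $(\eta m)^2=\eta^2(u-E)+\eta'\eta m$ at an
extremum of $\eta m$. For the second, square \eqref{RIC} and integrate.

The kernel $\cG(x,x')$ of $(L-E)^{-1}$ is a constant multiple of
$\varphi_+(x)\varphi_-(x')$ for $x\leq x'$. Put
\[
g(x)=\cG(x,x),\qquad\rho=\frac1{2g}=\frac{m_+-m_-}2,\qquad\Gamma=\int g.
\]
Then $\int\rho=\gamma$ and
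\begin{equation}\label{GODE}
-2gg''+(g')^2+4(u-E)g^2=1.
\end{equation}
We shall need three bounds:
\begin{equation}\label{GB}
\int_\R\cG(x,x')^2dx'\leq\frac{g(x)}{E_0-E},\qquad
g\leq\frac{\|u-E\|_{L^\infty}^{1/2}}{E_0-E},\qquad
\Gamma\geq\frac{\tanh(\gamma/2)}{E_0-E}.
\end{equation}
The first follows from the spectral theorem. It implies the second,
because $\cG(x,x')\geq g(x)\exp(-\|u-E\|_{L^\infty}^{1/2}|x-x'|)$ by
\eqref{RICB}. For the third, the resolvent on $L^2(\T)$ has diagonal
$\sum_n\cG(x,x+2\pi n)=g(x)\coth(\gamma/2)$, and its trace is at least
$(E_0-E)^{-1}$. The derivatives of $E_0$ and $g$ with respect to $u$ are
\begin{equation}\label{VAR}
dE_0[f]=\int f\varphi_0^2,\qquad dg[f](x)=-\int_\R\cG(x,x')^2f(x')\,dx'.
\end{equation}

For periodic $f$, let $\cS f$ be the periodic function with
$(\cS f)'=f-\chi\int f$ and $\int\chi\,\cS f=0$. Then
$\|\cS f\|_{L^\infty}\leq2\|f\|_{L^1}$ and $\cS(f')=f-\int\chi f$. Our
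interaction functional is
\begin{equation}\label{INT}
\cI=\int g\,\cS\rho,\qquad|\cI|\leq2\gamma\Gamma.
\end{equation}
To express its evolution, define
\begin{gather*}
P=2\sum_{i=0}^j(4E)^{j-i}R_i(u),\qquad Q=\partial_EP,\\
J=Pg+\tfrac12(gQ''+g''Q-g'Q')-2(u-E)gQ.
\end{gather*}

\begin{lemma}\label{L:ID}
In the direction $\px R_{j+1}(u)$ we have $dE_0=0$, $d\rho=(P\rho)'$,
$dg=J'$ and
\begin{equation}\label{MORA}
d\cI=-\Gamma\int\chi P\rho+\gamma\int\chi J+\int Q\rho^2.
\end{equation}
\end{lemma}

\begin{proof}
The skew-adjoint operator $\cL=-\px^3+4(u-E)\px+2u'$ annihilates any
product of two solutions of $L\varphi=E\varphi$. By \eqref{LENARD},
$\cL P=2\px R_{j+1}$. Taking $E=E_0$ in \eqref{VAR} gives $dE_0=0$.

Let $m=m_\pm$. Then $dm[f]$ is the periodic solution of
$(\px+2m)\,dm=f$, which is unique because $\int m\neq0$. By \eqref{RIC},
\[
(\px+2m)(Pm-\tfrac12P')'=\tfrac12\cL P=\px R_{j+1}.
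\]
Hence $dm=(Pm-\frac12P')'$. It follows that $d\rho=(P\rho)'$ and
$dg=(Pg)'-2P'g$.

Differentiating $\cL P=2\px R_{j+1}$ in $E$ gives $\cL Q=4P'$. Therefore
\[
4P'g=g\cL Q+Q\cL g=W',\qquad W=-gQ''-g''Q+g'Q'+4(u-E)gQ.
\]
Since $J=Pg-\frac12W$, this proves $dg=J'$. We now have
\[
d\cI=-\int J(\rho-\gamma\chi)+\int gP\rho-\Gamma\int\chi P\rho
=\frac14\int\frac Wg+\gamma\int\chi J-\Gamma\int\chi P\rho.
\]
Finally, an integration by parts and \eqref{GODE} give
\[
\int\frac Wg=\int Q\Big(-\frac{2g''}g+\frac{(g')^2}{g^2}+4(u-E)\Big)
=\int\frac Q{g^2}=4\int Q\rho^2.\qedhere
\]
\end{proof}

The last lemma of this section bounds the flux of volume from below when
there are no deep bound states.

\begin{lemma}\label{L:TRACE}
Let $u\in C^\infty(\T)$ and $a\geq0$ satisfy $E_0(u)\geq-a$. There are
$c_*,\delta_*>0$, depending only on $j$, such that
\begin{equation}\label{COER}
[R_{j+1}(u)]\geq c_*\|u\|^{j+1}\qquad\text{if }a\leq\delta_*\|u\|.
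\end{equation}
For every $a$,
\begin{equation}\label{COER3}
[R_3(u)]\geq-\tfrac{160}{27}a^3+\tfrac{40}3a^2[u].
\end{equation}
\end{lemma}

\begin{proof}
Let $V\in C_0^\infty(\R)$, and let $-\kappa_i^2$ be the negative
eigenvalues of $-\px^2+V$. By the trace formulas \cite{ZF}, there is a
positive measure on $\R$ whose moments $p_n$ of order $2n$ satisfy
\[
\int_\R R_{n+1}(V)=4^{n+1}\Big((2n+1)p_n+(-1)^{n+1}\sum_i\kappa_i^{2n+1}\Big),
\qquad n\geq0.
\]
By \cite{HLT}, $\sum\kappa_i\leq\frac12\|V\|_{L^1}$. Suppose that all
$\kappa_i^2\leq a$. The cases $n=0$ and $n=1$ give
$p_0\leq\|V\|_{L^1}$ and
$p_1\geq\frac1{16}\|V\|_{L^2}^2-a\|V\|_{L^1}$. H\"older's inequality gives
$p_1^j\leq p_jp_0^{j-1}$. Hence
\begin{equation}\label{TR1}
4^{-j-1}\int R_{j+1}(V)\geq
\frac{\big(\frac1{16}\|V\|_{L^2}^2-a\|V\|_{L^1}\big)_+^j}{\|V\|_{L^1}^{j-1}}
-a^j\|V\|_{L^1}.
\end{equation}
The cases $n=1$ and $n=2$ give
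\begin{equation}\label{TR2}
\int R_3(V)\geq-64a\sum_i\kappa_i^3\geq-12a\|V\|_{L^2}^2.
\end{equation}

Both inequalities hold with $u$ in place of $V$ and integrals over $\T$.
To see this, take $V=\eta u$, where $0\leq\eta\leq1$, $\eta=1$ for
$|x|\leq n^2$, $\eta=0$ for $|x|\geq n^2+n$, and each derivative of $\eta$
is $O(1/n)$. With $m=\varphi_0'/\varphi_0$,
\[
V=(\eta m)'+(\eta m)^2+(\eta-\eta^2)m^2-\eta'm+\eta E_0.
\]
Since $-\px^2+(\eta m)'+(\eta m)^2\geq0$, we have
$-\px^2+V\geq-a-O(1/n)$. Divide \eqref{TR1} and \eqref{TR2} by $n^2/\pi$
and let $n\to\infty$.

Now \eqref{COER} follows from \eqref{TR1} and
$\|u\|_{L^1}\leq\sqrt{2\pi}\|u\|$. For \eqref{COER3}, apply \eqref{TR2} to
$u-b$, where $b\geq0$ is a constant. This gives
\[
[R_3(u)]-30b[u^2]+30b^2[u]-10b^3\geq-12(a+b)\big([u^2]-2b[u]+b^2\big).
\]
The choice $b=2a/3$ cancels $[u^2]$ and leaves \eqref{COER3}.
\end{proof}

\section{Exponential Stabilization}\label{S:3}

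In this section we prove Theorem \ref{T:STAB}. The class \eqref{HAM} is
invariant under $u\mapsto u-\mu$, so we may assume $\mu=0$. We may also
discard the monomials of $h$ of degree less than two. Then
\[
\px\nabla H(u)=Au+\px N(u),\qquad
N(u)=\sum_{r=0}^{j-1}(-\px)^r\frac{\partial h}{\partial(\px^ru)}.
\]

\begin{lemma}\label{L:NL}
For $T\leq T_1$ and $k\geq0$, with constants depending on $T_1$ and $k$,
\begin{align}
\|\px N(u)-\px N(v)\|_{Y_{0,T}}
&\leq CT^{1/(4j)}(1+\|u\|_{0,T}+\|v\|_{0,T})^j\|u-v\|_{0,T},\label{NL1}\\
\|\px N(u)\|_{Y_{k,T}}
&\leq CT^{1/(4j)}(1+\|u\|_{0,T})^j\|u\|_{k,T}.\label{NL2}
\end{align}
If $h$ has no quadratic terms, the constant in \eqref{NL1} is
$O(\|u\|_{0,T}+\|v\|_{0,T})$ near the origin.
\end{lemma}

\begin{proof}
By density we may take $u$ and $v$ smooth. The dual of $Y_{0,T}$ is
$L^\infty L^2\cap L^2H^j$. Let $\phi$ belong to this space. Then
$\int\phi\,\px N(u)$ is a linear combination of terms
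$\int\prod_{i=1}^n\px^{r_i}v_i$, where $v_1=\phi$, $v_i=u$ for $i\geq2$,
and $2\leq n\leq j+2$. Here $r_1\leq j$, and $r_i\leq j-1$ for $i\geq2$.
Moreover $\sum r_i\leq2j-1$ if $n=2$, and $\sum r_i\leq2j+5-2n$ if
$n\geq3$. In both cases
\[
\sum r_i+\frac{n-2}2\leq2j-\frac12.
\]
Lemma \ref{L:GN} with $\ell=j$ thus gives $\sum\theta_i\leq2-1/(2j)$. By
H\"older's inequality in time, for arbitrary $v_i$,
\[
\int_0^T\!\!\int\prod_i|\px^{r_i}v_i|\leq CT^{1/(4j)}\prod_i\|v_i\|_{0,T}.
\]
This proves \eqref{NL1} and the last assertion. For \eqref{NL2}, apply the
same bound to $\px^{k+1}N(u)$. Now $v_i=\px^{k_i}u$ for $i\geq2$, with
$\sum k_i=k$, and we use
$\|\px^{k_i}u\|_{0,T}\leq C\|u\|_{0,T}^{1-k_i/k}\|u\|_{k,T}^{k_i/k}$.
\end{proof}

\begin{proposition}\label{P:GWP}
For $u_0\in L^2(\T)$, problem \eqref{CL} has a unique solution lying in
$Z_{0,T}$ for all $T$. It is smooth for $t>0$ and satisfies
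\begin{equation}\label{ENERGY}
\frac12\frac d{dt}\|u-\mu\|^2=-\cD(u-\mu).
\end{equation}
If $\|u_0-\mu\|\leq R$, then
\begin{equation}\label{SMOOTH}
\|u(t)-\mu\|_k\leq C(k,R)\|u_0-\mu\|,\qquad\tfrac12\leq t\leq1.
\end{equation}
Uniqueness in $Z_{0,T}$ persists when a source in $Y_{0,T}$ is added.
\end{proposition}

\begin{proof}
By Proposition \ref{P:LIN} and \eqref{NL1}, the map
\[
u\mapsto S_+(t)u_0+\int_0^tS_+(t-t')\,\px N(u(t'))\,dt'
\]
is a contraction on a ball of radius $C\|u_0\|$ in $Z_{0,T}$, for some
$T=T(R)$. The same estimates on short intervals give both uniqueness
statements.

If $u_0\in H^k$, then \eqref{NL2} shows that the Picard iterates are
bounded by $C\|u_0\|_k$ in $Z_{k,T_k}$, where $T_k$ depends only on $k$
and $R$. Thus $H^k$ regularity persists while the $L^2$ norm stays
bounded. Moreover, each interval of length $\tau\leq T_k$ contained in
$[0,T_k]$ contains a time at which
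$\|u\|_{k+j}\leq C\tau^{-1/2}\|u_0\|_k$. We restart from such a time and
iterate. This shows that $u$ is smooth for $t>0$, with $\|u(t)\|_k$
bounded by $C\|u_0\|$, locally uniformly in $t>0$.

Translation invariance of $H$ gives $\int u\,\px\nabla H(u)=0$, and
\eqref{ENERGY} follows. Hence the solution is global and \eqref{SMOOTH}
holds.
\end{proof}

We use the following form of the unique continuation theorem of Saut and
Scheurer \cite{SS}. \emph{Let $w$ be a smooth solution of
$\pt w=Aw+\sum_{r\leq2j-1}b_r(x,t)\px^rw$ on $\R\times(t_1,t_2)$, with
smooth coefficients $b_r$. If $w$ vanishes on $I\times(t_1,t_2)$, then
$w\equiv0$.}

\begin{proposition}\label{P:BALL}
For each $R>0$ there is $\vartheta(R)<1$ such that
$\|u(1)-\mu\|\leq\vartheta(R)\|u_0-\mu\|$ whenever $\|u_0-\mu\|\leq R$.
\end{proposition}

\begin{proof}
Suppose not. Then there are solutions $u_n$ with
$s_n=\|u_n(0)\|\in(0,R]$ and $\|u_n(1)\|/s_n\to1$. By \eqref{SMOOTH} and
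the equation, we may assume that $s_n\to s$ and that $u_n/s_n\to v$ in
$C^\infty(\T\times[\frac12,1])$. By \eqref{ENERGY}, $\|v(t)\|=1$ and
$\cD(v(t))=0$. Hence $\px^\nu v=0$ in $\omega$, and $Kv=0$. Therefore
\[
\pt v=Av+\px N_s(v),\qquad N_s(v)=s^{-1}N(sv),
\]
where $N_s$ is a polynomial in $s$ and so is defined also for $s=0$. The
function $w=\px v$ solves a linear equation of the form above and vanishes
in $\omega$. Thus $v(t)$ is constant in $x$. This constant is zero, since
$v=0$ in $\omega$ if $\nu=0$, and $[v]=0$ if $\nu=1$. This contradicts
$\|v(t)\|=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:STAB}]
The norm $\|u(t)-\mu\|$ does not increase, and the mean is conserved when
$\nu=1$. So Proposition \ref{P:BALL} can be iterated. After a time
depending on $R$ we have $\|u-\mu\|\leq1$. From then on the norm is
multiplied by at most $\vartheta(1)$ in each unit of time. The estimate in
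$H^k$ follows from \eqref{SMOOTH}.
\end{proof}

\section{Uniform Stabilization}\label{S:4}

We now work under the hypotheses of Theorem \ref{T:UNIF}. For use in
Section \ref{S:5} we allow a constant gain $\sigma$, and consider
\begin{equation}\label{CLS}
\pt u=\px R_{j+1}(u)+F,\qquad F=-\sigma K(u-\mu).
\end{equation}
Proposition \ref{P:GWP} applies, since $\sigma K$ has the form
\eqref{DAMP}. Throughout this section
\[
M=\|u_0-\mu\|\geq1+|\mu|,\qquad1\leq\sigma\leq M^{1/(100j)},\qquad
\Lambda=(\sigma M)^{2/3},
\]
and constants do not depend on $u_0$ or $\sigma$. We first show that the
solution quickly becomes smooth at frequency $\Lambda$.

\begin{lemma}\label{L:HIGH}
For $k\geq0$ and $t\geq\Lambda^{-2j}$,
\begin{equation}\label{HIGH}
\|u(t)\|_k\leq C_kM\Lambda^k,\qquad
\|\px^ku(t)\|_{L^\infty}\leq C_k\Lambda^{k+2}.
\end{equation}
\end{lemma}

\begin{proof}
The second bound follows from the first by interpolation, since
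$M\leq\Lambda^{3/2}$. By \eqref{ENERGY}, $\|u\|\leq CM$. Let $k\geq1$ and
put
\[
\ell=k+j,\qquad\Omega=\max\big(\Lambda,(\|u\|_\ell/M)^{1/\ell}\big),
\]
so that $\|u\|_r\leq CM\Omega^r$ for $r\leq\ell$.

Consider the integral of a fixed smooth function times a monomial of
degree $n\geq3$ and weight at most $2\ell+4$. The monomial has at most
$2\ell+4-2n$ derivatives. After integrating by parts, each factor carries
at most $\ell-1$ of them. By Lemma \ref{L:GN} the integral is bounded by
\begin{equation}\label{CUBIC}
CM^2\Omega^{2\ell}(M\Omega^{-3/2})^{n-2}
\leq C\sigma^{-1}M^2\Omega^{2\ell-1}\Lambda.
\end{equation}

We differentiate $\int\psi e_k$ and use the local conservation law for
$e_k$. The quadratic terms form the left side of \eqref{KATO}. The terms
of higher degree are those just considered, some of them multiplied by
$\sigma$. The remaining terms contain $\mu$. They are multiples of
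$\sigma$ times integrals of monomials of weight at most $2k+2$, and are
$O(\sigma M\Omega^{2k})$. Since $\sigma\leq\Lambda$, we obtain
\[
\frac d{dt}\int\psi e_k\leq-\|\px^\ell u\|^2+CM^2\Omega^{2\ell-1}\Lambda
\leq-cM^2\Omega^{2\ell}+CM^2\Lambda^{2\ell}.
\]
Next apply \eqref{CUBIC} to $h_k$, with $k$ in place of $\ell$. It shows
that, for a suitable $C_0$,
\[
\mathcal E=C_0+\frac1{M^2\Lambda^{2k}}\int\psi e_k
\quad\text{is comparable to}\quad1+\frac{\|u\|_k^2}{M^2\Lambda^{2k}}.
\]
In particular $\mathcal E\leq C(\Omega/\Lambda)^{2k}$, so that
$d\mathcal E/dt\leq\Lambda^{2j}(C-c\,\mathcal E^{1+j/k})$ for $t>0$. This
inequality forces $\mathcal E\leq C$ for $t\geq\Lambda^{-2j}$, whatever
the behaviour of $\mathcal E$ near $t=0$.
\end{proof}

The next proposition is the core of the paper.

\begin{proposition}\label{P:KEY}
There are $M_*\geq1+|\mu|$ and $\epsilon_*\in(0,1)$ such that, if
$M\geq M_*$, the solution of \eqref{CLS} satisfies
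$\|u(1/\sigma)-\mu\|\leq(1-\epsilon_*)M$.
\end{proposition}

\begin{proof}
Write $\cD(t)=\cD(u(t)-\mu)$. Suppose the statement is false. By
\eqref{ENERGY} there is a sequence of solutions along which
\[
M\to\infty,\qquad\sigma\int_0^{1/\sigma}\cD\,dt\leq\epsilon M^2,
\qquad0<\epsilon\to0.
\]
We omit the index, and $o(1)$ refers to this sequence. We have
$\|u(t)\|=(1+o(1))M$ for $t\leq1/\sigma$.

Let $t_0$ maximize $\int_0^t\cD\,dt'-8\epsilon M^2t$ over
$[1/(2\sigma),1/\sigma]$. Comparison with the left endpoint gives
$t_0\leq5/(8\sigma)$. We move the origin of time to $t_0$. For large $M$,
the bounds \eqref{HIGH} then hold for all $t\geq0$, and
\begin{equation}\label{MAX}
\frac1\tau\int_0^\tau\cD\,dt\leq8\epsilon M^2,\qquad0<\tau\leq\frac3{8\sigma}.
\end{equation}
All times considered below are $O(M^{-j})$, so \eqref{MAX} applies to
them. The letter $B$ denotes a large fixed number. Terms $o(1)$ may depend
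on $B$, but the constants $c$ and $C$ do not.

\medskip
\noindent{\it (Step 1: the solution is nearly constant on $I$.)}\\
For a constant $\alpha=O(M)$, put
\[
z=M^{-1}\|u-\alpha\|_{H^j(I)},\qquad\Phi=z^{1/2}+z^2.
\]
We claim that, for $0\leq r\leq2j-2$,
\begin{equation}\label{LOC0}
\|\px^r(u-\alpha)\|_{L^\infty(I)}\leq CM^{(r+2)/2}
\begin{cases}z^{1/2}&\text{if }z\leq1,\\
z^{(r+2)/(j+1)}&\text{if }z\geq1.\end{cases}
\end{equation}
If $r\leq j-1$, interpolation between $L^2(I)$ and $H^j(I)$ bounds the
left side by $CM\min(z,z^{(r+1/2)/j})$. This suffices, because
$(r+\frac12)/j\leq(r+2)/(j+1)$. If $r\geq j$, we interpolate between
$H^j(I)$ and $H^{3j}(I)$ and use \eqref{HIGH}. With
$s=(r+\frac12-j)/(2j)\in(0,\frac12)$, the left side is at most
\[
C(Mz)^{1-s}(M\Lambda^{3j})^s=CM(\sigma M)^{r+1/2-j}z^{1-s}
\leq CM^{1+r/2}z^{1-s}.
\]
Here we used $r+\frac12-j\leq(r-1)/2$ and $\sigma^j\leq M^{1/2}$. This
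proves \eqref{LOC0}.

Let $p$ be a differential polynomial of weight $w\leq2j+2$ that involves
derivatives of order at most $2j-2$. Expanding in powers of $\alpha$ and
$u-\alpha$, we deduce from \eqref{LOC0} that
\begin{equation}\label{LOC}
\|p(u)-p(\alpha)\|_{L^\infty(I)}\leq CM^{w/2}\Phi.
\end{equation}
This applies to the nonlinear part of $R_{j+1}$. The linear part can be
integrated by parts. Hence, for a fixed $\eta\in C_0^\infty(I)$,
\begin{equation}\label{LOCR}
\int\eta R_{j+1}(u)=R_{j+1}(\alpha)\int\eta+O(M+M^{j+1}\Phi).
\end{equation}

We now choose $\alpha$. If $\nu=0$, we take $\alpha=0$, so that
$Mz\leq C(\cD^{1/2}+1)$. If $\nu=1$, put $\alpha(t)=\int\chi u(t)$. By
Poincar\'e's inequality, $\|u-\alpha(t)\|_{H^j(I)}\leq C\cD^{1/2}$. Also
\[
\frac{d\alpha}{dt}=-\int\chi'R_{j+1}(u)+O(\sigma M).
\]
Apply \eqref{LOCR} with $\eta=\chi'$ and the constant $\alpha(t)$, and
integrate using \eqref{MAX}. We find $\alpha(t)-\alpha(0)=o(M)$ for
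$t\leq BM^{-j}$, and we take $\alpha=\alpha(0)$. In both cases, for every
fixed $B$,
\begin{equation}\label{PHI}
\sup_{0<\tau\leq BM^{-j}}\frac1\tau\int_0^\tau\Phi\,dt\to0.
\end{equation}
In particular $\Phi\to0$ at $t=0$.

\medskip
\noindent{\it (Step 2: the damping barely moves the spectrum.)}\\
Put
\[
y=1+M^{-1}\cD^{1/2},\qquad
b=\sigma M\Lambda^{j-11/8}=(\sigma M)^{2j/3+1/12}.
\]
Then $b=o(M^j)$, and $\int_0^\tau y^2dt\leq C\tau$ by \eqref{MAX}. We
claim that, for $E<E_0$,
\begin{equation}\label{FORCE}
|dE_0[F]|\leq Cby^2(M+|E_0|),\qquad
|dg[F]|\leq Cby^2\,\frac{M+|E|}{E_0-E}\,g.
\end{equation}

Let $a_r=\|\zeta^r\px^ru\|$. Integration by parts gives
$a_r^2\leq a_{r-1}a_{r+1}+Ca_{r-1}a_r$. By induction and Young's
inequality, $a_r\leq C(a_0+a_j)\leq CMy$ for $r\leq j$. Sobolev's
inequality then gives
\begin{equation}\label{WSUP}
\|\zeta u\|_{L^\infty}+\|\zeta^2u'\|_{L^\infty}\leq CMy.
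\end{equation}
The function $v=\zeta^j\px^ju$ satisfies $\|v\|\leq My$ and
$\|v\|_k\leq CM\Lambda^{k+j}$. Interpolating with $k=8j^2$, we get
\[
\|v\|_{W^{j-2,\infty}}\leq CMy\Lambda^{(j-3/2)(1+j/k)}
\leq CMy\Lambda^{j-11/8}.
\]
Write $F=F_2''+F_0$, where $F_2=(-1)^{j+1}\sigma\px^{j-2}(\zeta^jv)$. If
$\nu=0$, then $F_0=-\sigma\zeta^{2j}(u-\mu)$. If $\nu=1$, then $j=2$ and
$F_0=\sigma(\zeta^2v+4\zeta^3\zeta'u')$. In both cases
\[
|F_2|\leq Cby\zeta^2,\qquad|F_0|\leq Cby.
\]

Let $\varphi$ be $\varphi_\pm$, or $\varphi_0$ with $E=E_0$, and let
$m=\varphi'/\varphi$. Then $(\varphi^2)''=2(m^2+u-E)\varphi^2$. By
\eqref{RICB} with $\eta=\zeta$, and by \eqref{WSUP},
\begin{equation}\label{PTW}
|F_2(\varphi^2)''+F_0\varphi^2|\leq Cby^2(M+|E|)\varphi^2.
\end{equation}
Two integrations by parts in \eqref{VAR} now give the first bound in
\eqref{FORCE}. For the second, note that $\cG(x,\cdot)$ is a multiple of
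$\varphi_+$ or $\varphi_-$ on each side of $x$, and that the derivative of
its square jumps by $-2g(x)$ at $x$. Hence
\[
|dg[F](x)|\leq Cby^2(M+|E|)\int_\R\cG(x,x')^2dx'+2|F_2(x)|g(x).
\]
We conclude by \eqref{GB} and the bound $E_0-E\leq C(M+|E|)$.

Write $E_0(t)=E_0(u(t))$. By Lemma \ref{L:ID}, its time derivative is
$dE_0[F]$. Gronwall's lemma gives, for every fixed $B$ and large $M$,
\begin{equation}\label{DRIFT}
|E_0(t)-E_0(0)|\leq C(M+|E_0(0)|)\,bt,\qquad0\leq t\leq BM^{-j}.
\end{equation}

\medskip
\noindent{\it (Step 3: there are no deep bound states.)}\\
We claim that
\begin{equation}\label{NODEEP}
E_0(0)\geq\alpha-o(M).
\end{equation}
Suppose instead that, along a subsequence,
\[
\kappa^2:=\alpha-E_0(0)\geq\delta M
\]
for some $\delta>0$. In this step constants may depend on $\delta$. By
\eqref{HIGH}, $\kappa\leq C\Lambda$. Put
\[
d_0=M^{-1/50}\kappa^{2j-3}\Lambda^{4-2j},\qquad E=E_0(0)-d_0,\qquad
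\tau=B\kappa^{-2j}.
\]
Then $M+|E|\leq C\kappa^2$ and $\tau\leq B\delta^{-j}M^{-j}$. Also
$d_0=o(\kappa)$, and $1/d_0$ is bounded by a power of $M$. Since
$\kappa^2\geq\delta M$ and $\sigma^{2j}\leq M^{1/50}$,
\begin{equation}\label{EXPO}
\frac{b\kappa^2\tau}{d_0}=BM^{1/50}(\sigma M)^{2j-31/12}\kappa^{5-4j}
\leq CBM^{1/25-1/12}\to0.
\end{equation}
By \eqref{DRIFT}, $E_0(t)-E\geq d_0/2$ on $[0,\tau]$. We evaluate $g$,
$\rho$, $\gamma$, $\Gamma$ and $\cI$ at the fixed energy $E$.

From \eqref{RICB} we have
\begin{equation}\label{RHO}
\gamma\leq C\|\rho\|_{L^4}\leq C\kappa.
\end{equation}
Let $\beta=b\kappa^2y^2/d_0$. By \eqref{FORCE}, $|dg[F]|\leq C\beta g$,
and hence $|d\rho[F]|\leq C\beta\rho$. By \eqref{EXPO},
$\int_0^\tau\beta\,dt\to0$. The unforced flow conserves $\Gamma$, by Lemma
\ref{L:ID}. It follows that on $[0,\tau]$
\begin{equation}\label{GAMMA}
\Gamma(t)=(1+o(1))\Gamma(0),\qquad|\cI|\leq C\kappa\Gamma,\qquad
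|d\cI[F]|\leq C\beta\kappa\Gamma.
\end{equation}

By \eqref{LOC} there is $\Phi_0>0$ such that $u-E\geq\kappa^2/2$ on $I$
whenever $\Phi\leq\Phi_0$. Call such times \emph{good}. At good times, and
for large $M$,
\begin{equation}\label{GOOD}
g\leq2/\kappa\quad\text{and}\quad\rho\geq\kappa/4\qquad\text{on }\supp\chi.
\end{equation}
Indeed, by \eqref{GODE} the function $\phi=g^{1/2}$ solves
$\phi''=(u-E)\phi-\frac14\phi^{-3}$. Thus $\phi''\geq\kappa^2\phi/4$ at
the points of $I$ where $\phi\geq\kappa^{-1/2}$. The maximum principle
gives
\[
\phi(x)\leq\kappa^{-1/2}
+2\|\phi\|_{L^\infty}e^{-\kappa\operatorname{dist}(x,\partial I)/2},
\qquad x\in I.
\]
By \eqref{GB}, $\|\phi\|_{L^\infty}$ is bounded by a power of $M$, and
\eqref{GOOD} follows. The time $t=0$ is good, so $\gamma(0)\geq c\kappa$.
The last bound in \eqref{GB}, together with \eqref{GAMMA}, now gives
\begin{equation}\label{BIG}
\Gamma(t)\geq c/d_0,\qquad0\leq t\leq\tau.
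\end{equation}

We estimate the three terms of \eqref{MORA}. Let $P_\alpha$ be the value
of $P$ at the constant $\alpha$. If $\nu=0$, then $P_\alpha=(4E)^j$. If
$\nu=1$, then $P_\alpha=16E^2+8E\alpha+6\alpha^2$, which is a positive
definite form. In both cases $|P_\alpha|\geq c\kappa^{2j}$. Let
$\varsigma$ be the sign of $P_\alpha$. By \eqref{LOC},
$P=P_\alpha+O(\kappa^{2j}\Phi)$ on $I$. Using \eqref{RHO}, we get
\begin{equation}\label{TERM1}
\varsigma\int\chi P\rho\geq\kappa^{2j+1}(c-C\Phi).
\end{equation}
At good times this follows from \eqref{GOOD}. At the other times it
follows from $\rho>0$ and $\Phi>\Phi_0$.

Next, integration by parts gives
\[
\int\chi J=\int g\Big(\chi P+\tfrac12\chi Q''+\tfrac12(\chi Q)''
+\tfrac12(\chi Q')'-2\chi(u-E)Q\Big).
\]
The bracket vanishes outside $\supp\chi$, and it is at most
$C\kappa^{2j}(1+\Phi)$ in size by \eqref{LOC}. At good times the integral
of $g$ over $\supp\chi$ is at most
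$C/\kappa\leq C(d_0/\kappa)\Gamma=o(\Gamma)$. At the other times we bound
it by $\Gamma$. Hence
\begin{equation}\label{TERM2}
\Big|\gamma\int\chi J\Big|\leq\kappa^{2j+1}\Gamma\,(C\Phi+o(1)).
\end{equation}

Finally, \eqref{HIGH} gives $\|R_i(u)\|\leq CM\Lambda^{2i-2}$ for
$i\geq1$. Since $M\leq C\kappa^2$ and $\kappa\leq C\Lambda$, we have
$\|Q\|\leq C\kappa^2\Lambda^{2j-4}$. By \eqref{RHO} and \eqref{BIG},
\begin{equation}\label{TERM3}
\Big|\int Q\rho^2\Big|\leq C\kappa^4\Lambda^{2j-4}
=CM^{-1/50}\kappa^{2j+1}/d_0=o(\kappa^{2j+1}\Gamma).
\end{equation}

Combining \eqref{MORA}, \eqref{GAMMA} and \eqref{TERM1}--\eqref{TERM3}, we
arrive at
\[
-\varsigma\frac{d\cI}{dt}\geq\kappa^{2j+1}\Gamma\,(c-C\Phi-o(1))
-C\beta\kappa\Gamma.
\]
Integrate over $[0,\tau]$ and divide by $\kappa\Gamma(0)$. By \eqref{PHI}
and \eqref{GAMMA}, we obtain $cB\leq C+o(1)$. This is false for large $B$,
and \eqref{NODEEP} is proved.

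\medskip
\noindent{\it (Step 4: the flux of volume.)}\\
Now let $\tau=BM^{-j}$. By \eqref{NODEEP} and the bound $E_0\leq[u]$, we
have $E_0(0)=O(M)$. Thus \eqref{DRIFT} gives
\begin{equation}\label{NODEEP2}
E_0(t)\geq\alpha-o(M),\qquad0\leq t\leq\tau.
\end{equation}
Multiplying \eqref{CLS} by $\psi$, we find
\[
\frac d{dt}\int\psi u=-2\pi[R_{j+1}(u)]+2\pi\int\chi R_{j+1}(u)+O(\sigma M).
\]
Since $\int\psi u=O(M)$, it follows from \eqref{LOCR} and \eqref{PHI} that
\begin{equation}\label{FLUX}
\frac1\tau\int_0^\tau[R_{j+1}(u)]\,dt
\leq R_{j+1}(\alpha)+\big(C/B+o(1)\big)M^{j+1}.
\end{equation}
We may assume that $\alpha/M$ converges to a limit $\alpha_*$.

Suppose that $\alpha_*=0$, as is always the case when $\nu=0$. Then
\eqref{NODEEP2} and \eqref{COER} bound the left side of \eqref{FLUX} from
below by $(c_*-o(1))M^{j+1}$. This is impossible for large $B$.

Otherwise $\nu=1$, $j=2$ and $[u]=\mu$. Since $E_0\leq\mu$, the bound
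\eqref{NODEEP2} forces $\alpha_*<0$. We apply \eqref{COER3} with
$a=(|\alpha_*|+o(1))M$, and note that $R_3(\alpha)=10\alpha^3$. In the
limit, \eqref{FLUX} becomes
\[
-\tfrac{160}{27}|\alpha_*|^3\leq-10|\alpha_*|^3+C/B.
\]
This too is impossible for large $B$, and the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:UNIF}]
Take $\sigma=1$. By Propositions \ref{P:BALL} and \ref{P:KEY}, every
solution satisfies
\[
\|u(1)-\mu\|\leq\max\big(\vartheta(M_*),1-\epsilon_*\big)\|u_0-\mu\|.
\]
Iteration gives \eqref{UNIF}. For the estimate in $H^k$, we regard
$u(t-1)$ as initial data. We use Lemma \ref{L:HIGH} if
$\|u(t-1)-\mu\|\geq1+|\mu|$, and \eqref{SMOOTH} otherwise.
\end{proof}

\begin{remark}\label{R:VOL}
For every $j$, uniform decay is compatible with conservation of volume if
the controller has one scalar state. Let $[u_0]=\mu$, and let $v$ solve
\eqref{CL} with $\nu=0$ and $v(0)=u_0$. Put $q=\int(v-\mu)$ and
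$u=v-q\chi$. Then $[u]=\mu$, and $u$ satisfies \eqref{UNIF}. It solves
\eqref{HIER} with a force of mean zero, supported in $\overline\omega$,
which is a function of $(u,q)$. The state $q$ obeys
$dq/dt=-\int\zeta^{2j}(u+q\chi-\mu)$ with $q(0)=0$.
\end{remark}

\section{Exact Controllability}\label{S:5}

In this section $\nabla H=R_{j+1}$, $\mu=0$ and $K=K_0$. We call
$u\in Z_{0,T}$ a \emph{trajectory} if the force
$F=\pt u-\px R_{j+1}(u)$ lies in $Y_{0,T}$ and is supported in
$\overline\omega\times[0,T]$. Solutions of \eqref{CLS} are trajectories,
and trajectories can be concatenated. We begin with a local result, based
on Russell's principle \cite{Russell} that stabilizability in both
directions of time implies controllability.

\begin{proposition}\label{P:LOCAL}
There are $T_1,\delta_1>0$ such that every $u_0$ with
$\|u_0\|\leq\delta_1$ is joined to $0$ by a trajectory on $[0,T_1]$.
\end{proposition}

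\begin{proof}
Theorem \ref{T:STAB} with $h=0$, together with a reflection, provides
$T_1$ such that both $S_\pm(T_1)$ have norm at most $1/2$ on $L^2(\T)$.
Given $p\in L^2(\T)$ and $f\in Y_{0,T_1}$, put
\[
v(t)=S_+(t)p+\int_0^tS_+(t-t')f(t')\,dt',\qquad
w(t)=S_-(T_1-t)v(T_1).
\]
Then $u=v-w$ satisfies $u(T_1)=0$ and
\begin{equation}\label{RUSS}
\pt u=Au+f-K(v+w).
\end{equation}
Since $1-S_-(T_1)S_+(T_1)$ is invertible, there is exactly one $p$ for
which $u(0)=u_0$. By Proposition \ref{P:LIN}, this defines a bounded
linear map $u=\mathcal R(u_0,f)$ from $L^2(\T)\times Y_{0,T_1}$ to
$Z_{0,T_1}$.

The density $h_j$ has no quadratic terms. By Lemma \ref{L:NL}, the map
$u\mapsto\mathcal R(u_0,\px N(u))$ is therefore a contraction on a small
ball of $Z_{0,T_1}$ when $u_0$ is small. By \eqref{RUSS}, its fixed point
is a trajectory, with force $-K(v+w)\in L^2(0,T_1;H^{-j}(\T))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:CONT}]
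We first join $u_0$ to $0$ in a time that does not depend on $u_0$. As
long as the current state has norm $M\geq M_*$, we run \eqref{CLS} with
$\sigma=M^{1/(100j)}$ for a time $1/\sigma$. By Proposition \ref{P:KEY},
each stage multiplies the norm by at most $1-\epsilon_*$. Counting the
stages backwards from the last one, we see that their total duration is at
most
\[
\sum_{n\geq0}(1-\epsilon_*)^{n/(100j)}<\infty.
\]
The norm is now below $M_*$. A further fixed time with $\sigma=1$ brings
it below $\delta_1$, and Proposition \ref{P:LOCAL} then leads to $0$.

Next we use reversibility, as in \cite{LRZ}. Each monomial of $R_{j+1}$
contains an even number of derivatives, so \eqref{HIER} is invariant under
$(x,t)\mapsto(-x,-t)$. We apply the preceding construction to $u_1(-x)$
and $\zeta(-x)$, and reflect it. This joins $0$ to $u_1$ in a bounded
time. Waiting at $0$ in between, we obtain a trajectory $u$ from $u_0$ to
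$u_1$ on $[0,T]$, for every $T\geq T_0$. Let $F$ be its force.

If $[u_0]=[u_1]$, put $q(t)=\int(u(t)-u_0)$. Then $q(0)=q(T)=0$ and
$dq/dt=\int F\in L^1(0,T)$. The function $\tilde u=u-q\chi$ has constant
mean and the same endpoints as $u$. Its force is
\[
\tilde F=F-\frac{dq}{dt}\chi+qA\chi+\px N(u)-\px N(\tilde u).
\]
This lies in $Y_{0,T}$ by Lemma \ref{L:NL}, is supported in
$\overline\omega\times[0,T]$, and has mean zero. In this case we replace
$(u,F)$ by $(\tilde u,\tilde F)$.

The control $f=F+K_1u$ now has all the required properties. Uniqueness of
the solution follows from Proposition \ref{P:GWP}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BKV}
B.~Bringmann, R.~Killip, and M.~Vi\c{s}an.
Global well-posedness for the fifth-order KdV equation in $H^{-1}(\R)$.
{\em Ann. PDE}, 7:21, 2021.

\bibitem{CKV}
R.~de~A. Capistrano-Filho, C.~Kwak, and F.~J. Vielma Leal.
On the control issues for higher-order nonlinear dispersive equations on
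the circle. arXiv:2109.00147.

\bibitem{CKSTT}
J.~Colliander, M.~Keel, G.~Staffilani, H.~Takaoka, and T.~Tao.
Global existence and scattering for rough solutions of a nonlinear
Schr\"odinger equation on $\R^3$.
{\em Comm. Pure Appl. Math.}, 57:987--1014, 2004.

\bibitem{Dickey}
L.~A. Dickey.
{\em Soliton Equations and Hamiltonian Systems}.
World Scientific, second edition, 2003.

\bibitem{FS}
C.~Flores and D.~L. Smith.
Control and stabilization of the periodic fifth order Korteweg-de Vries
equation. arXiv:1706.04798.

\bibitem{GG}
O.~Glass and S.~Guerrero.
On the controllability of the fifth-order Korteweg-de Vries equation.
{\em Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 26:2181--2209, 2009.

\bibitem{HLT}
D.~Hundertmark, E.~H. Lieb, and L.~E. Thomas.
A sharp bound for an eigenvalue moment of the one-dimensional
Schr\"odinger operator.
{\em Adv. Theor. Math. Phys.}, 2:719--731, 1998.

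\bibitem{KM}
T.~Kappeler and J.-C. Molnar.
On the wellposedness of the KdV/KdV2 equations and their frequency maps.
{\em Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 35:101--160, 2018.

\bibitem{Kato}
T.~Kato.
On the Cauchy problem for the (generalized) Korteweg-de Vries equation.
In {\em Studies in Applied Mathematics}, volume~8 of {\em Adv. Math.
Suppl. Stud.}, pages 93--128. Academic Press, 1983.

\bibitem{KP}
C.~E. Kenig and D.~Pilod.
Local well-posedness for the KdV hierarchy at high regularity.
{\em Adv. Differential Equations}, 21:801--836, 2016.

\bibitem{KV}
R.~Killip and M.~Vi\c{s}an.
KdV is well-posed in $H^{-1}$.
{\em Ann. of Math.}, 190:249--305, 2019.

\bibitem{KKL}
F.~Klaus, H.~Koch, and B.~Liu.
Well-posedness for the KdV hierarchy. Preprint, 2023.

\bibitem{Kwak}
C.~Kwak.
Local well-posedness for the fifth-order KdV equations on $\T$.
{\em J. Differential Equations}, 260:7683--7737, 2016.

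\bibitem{LRZ}
C.~Laurent, L.~Rosier, and B.-Y. Zhang.
Control and stabilization of the Korteweg-de Vries equation on a periodic
domain.
{\em Comm. Partial Differential Equations}, 35:707--744, 2010.

\bibitem{LR}
F.~Linares and L.~Rosier.
Control and stabilization of the Benjamin-Ono equation on a periodic
domain.
{\em Trans. Amer. Math. Soc.}, 367:4595--4626, 2015.

\bibitem{Russell}
D.~L. Russell.
Controllability and stabilizability theory for linear partial differential
equations: recent progress and open questions.
{\em SIAM Rev.}, 20:639--739, 1978.

\bibitem{RZ}
D.~L. Russell and B.-Y. Zhang.
Exact controllability and stabilizability of the Korteweg-de Vries
equation.
{\em Trans. Amer. Math. Soc.}, 348:3643--3672, 1996.

\bibitem{SS}
J.-C. Saut and B.~Scheurer.
Unique continuation for some evolution equations.
{\em J. Differential Equations}, 66:118--139, 1987.

\bibitem{Tao}
T.~Tao.
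Two remarks on the generalised Korteweg-de Vries equation.
{\em Discrete Contin. Dyn. Syst.}, 18:1--14, 2007.

\bibitem{ZF}
V.~E. Zakharov and L.~D. Faddeev.
Korteweg-de Vries equation: a completely integrable Hamiltonian system.
{\em Funct. Anal. Appl.}, 5:280--287, 1971.

\bibitem{ZZ}
X.~Zhao and B.-Y. Zhang.
Global controllability and stabilizability of Kawahara equation on a
periodic domain.
{\em Math. Control Relat. Fields}, 5:335--358, 2015.

\end{thebibliography}
\end{document}
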